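# Self-similar blow-up for the fully parabolic Keller–Segel system in arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the fully parabolic Keller–Segel system has solutions blowing up in finite time in every smooth bounded domain of $\mathbb R^N$, $3\le N\le 9$, for every relaxation time $\tau>0$. The blow-up is of type I, is asymptotically self-similar, and occurs at any prescribed interior point. For every $N\ge3$ and small $\tau$, it occurs for an open set of data, with no symmetry assumption. The stability proof extends the wave operator of Li and Zhou to all dimensions and all angular degrees.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a smooth bounded domain and $\tau>0$. We study

$$u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad \tau v_t=\Delta v-v+u,\qquad \partial_nu=\partial_nv=0\ \text{ on }\partial\Omega. \tag{1}$$

The classical case is $\tau=1$. We take data in
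$$\mathcal X=\{(u_0,v_0)\in C(\bar\Omega)\times C^1(\bar\Omega):\ u_0\ge0,\ \partial_nv_0=0\}.$$
Adding a constant to $v_0$ changes neither $u$ nor $\nabla v$, so the sign of $v_0$ plays no role.

### Previous results

For $N\ge3$, Winkler [22] proved finite-time blow-up for radial solutions in a ball. His blow-up data are dense among radial data in $L^p\times W^{1,2}$ for $p<2N/(N+2)$. The proof is an energy argument and gives no rate or profile.

For $N=2$, Herrero and Velázquez [12] constructed radial blow-up, and radial solutions can be restricted to sectors [7]. In general simply connected planar domains, Horstmann and Wang [13] found unbounded solutions, but these might be global.

Finite-time blow-up in a general domain has remained open. In April 2026, Heihoff and Winkler [10] noted that for $N\ge3$ "only some radial blow-up solutions seem to have been constructed so far". We also know of no earlier type I or backward self-similar solution for $\tau>0$. A very recent preprint [18] announces a blow-up criterion in higher dimensions; we have not been able to consult its text.

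Much more is known for the parabolic–elliptic system ($\tau=0$) on $\mathbb R^N$. It has the explicit self-similar profile [1]
$$Q(y)=\frac{4(N-2)(2N+|y|^2)}{(2(N-2)+|y|^2)^2},$$
and infinitely many others if $3\le N\le9$ [1, 11, 21]. For $N=3$, Glogić and Schörkhuber [8] proved radial stability of $Q$, and Li and Zhou [17] proved nonradial stability. For the other profiles see [5, 15].

### Results

Throughout, $N\ge3$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. A **profile** is a pair $(U,B)$, with $B=\nabla V$ and $U,V$ smooth and radial on $\mathbb R^N$, such that $U\simeq\langle y\rangle^{-2}$, $|B|\lesssim\langle y\rangle^{-1}$, and

$$\Delta U-\tfrac12y\cdot\nabla U-U=\nabla\cdot(UB),\qquad \Delta B+\nabla U=\tfrac\tau2(B+y\cdot\nabla B). \tag{2}$$

For a suitable constant $c$, the functions $u=(-t)^{-1}U(x/\sqrt{-t})$ and $v=V(x/\sqrt{-t})-c\log(-t)$ then solve (1) on $\mathbb R^N$ without the term $-v$.

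A solution of (1) **blows up at $(a,T)$ with profile $(U,B)$** if $u$ and $\nabla v$ stay bounded outside each neighbourhood of $a$ and, for some $\delta>0$,
$$\sup_{x\in\Omega}\left(\Big|(T-t)u-U\Big(\tfrac{x-a}{\sqrt{T-t}}\Big)\Big|+\Big|\sqrt{T-t}\,\nabla v-B\Big(\tfrac{x-a}{\sqrt{T-t}}\Big)\Big|\right)\le C(T-t)^\delta .$$

Below, **dense** means dense in $\mathcal X$ for the norm of $L^p\times W^{1,q}$, for all $1\le p<N/2$ and $1\le q<N$.

**Theorem A (stable blow-up).** For every $N\ge3$ there is $\tau_0>0$ such that for each $0<\tau<\tau_0$ there is a profile with the following property. For every $\Omega$, the data whose solutions blow up with this profile contain a dense set that is open in $\mathcal X$ for the $C^0\times C^1$ topology.

**Theorem B (all relaxation times).** Let $3\le N\le9$ and $\tau>0$. There are infinitely many profiles. For each profile, each $\Omega$ and each $a\in\Omega$, the data whose solutions blow up at the point $a$ with that profile are dense.

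In particular, the classical three-dimensional system blows up in every smooth bounded domain, with arbitrarily small mass. For $\tau=1$, density fails at the endpoint $(p,q)=(N/2,N)$, where small data give global solutions [2].

Theorem A rests on the following spectral result. Put $R_0=\nabla(-\Delta)^{-1}$ and
$$L_0f=\Delta f-\tfrac12y\cdot\nabla f-f-\nabla\cdot(fR_0Q+QR_0f).$$
Let $\mathcal Z$ be the span of the eigenfunctions $Q+\frac12y\cdot\nabla Q$ (eigenvalue $1$) and $\partial_jQ$ (eigenvalue $\frac12$).

**Theorem C.** Let $N\ge3$ and $\operatorname{Re}\lambda\ge0$. If $f$ is smooth, $|f|\lesssim\langle y\rangle^{-2}$ and $(L_0-\lambda)f\in\mathcal Z$, then $f\in\mathcal Z$.

For $N=3$ this is the mode stability of [17], whose proof evaluates two integrals numerically. Our proof uses no numerics.

We do not prove stability at $\tau=1$, and $\tau_0$ is not explicit. The case $N\ge10$ with $\tau\ge\tau_0$ is not covered.

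**Sources of the ideas.** The key idea of Li and Zhou, adapted from Li, Wei and Zhang [16], is to build from the translation mode a transformation that removes this mode and makes the operator local. In Section 2 we use the same construction in every angular degree, including those with no symmetry mode, and combine it with a maximum principle. Perturbation in $\tau$ was used for forward self-similar solutions in [3]. Section 5 uses topological shooting as in [20].

Theorem B does not need the wave operator. It follows the matching strategy of [4, 21], and its main new ingredient is Lemma 5.

## 2. The wave operator and the proof of Theorem C

The notation of this section is local, except for $r=|y|$, $D=r\partial_r$ and $\Delta_n=\partial_r^2+\frac{n-1}r\partial_r$. Put
$$b=2(N-2),\qquad x=b+r^2,\qquad z=4/x,\qquad k=-z'/r=8/x^2 .$$
Then $Q=(D+N)z=2b/x+8b/x^2$, $R_0Q=-zy$, and $Q'/r=-(D+N+2)k$. We will use

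$$Dx^{-j}=-2j(x^{-j}-bx^{-j-1}),\qquad \Delta_{n+2}x^{-j}=-2j\big[(n-2j)x^{-j-1}+2(j+1)bx^{-j-2}\big]. \tag{3}$$

Since $L_0$ commutes with rotations, we may assume $f=F(r)\mathcal H(y)$, where $\mathcal H$ is a homogeneous harmonic polynomial of degree $l$. The function $F$ is smooth, even, and $O(\langle r\rangle^{-2-l})$. Let $n=N+2l$, and let
$$AF(r)=\int_0^1t^{n-1}F(rt)\,dt$$
be the inverse of $D+n$. Define
$$M=AF,\qquad h=M/k,\qquad \Phi(r)=\int_r^\infty M(s)s\,ds .$$
For $l=0$, take instead any primitive $\Phi$ of $-rM$.

We have $M=O(\langle r\rangle^{-2-l})$ and $h=O(\langle r\rangle^{2-l})$. Also $R_0f=\nabla(\Phi\mathcal H)$. Thus $L_0$ acts on $F$ by
$$L_0F=\Delta_nF-\tfrac12(D+l+2)F+z(D+l)F+2QF+rQ'M-l\tfrac{Q'}r\Phi .$$

**Lemma 1.** With $\mathcal D=\Delta_{n+2}-(\frac12+z)D$,

$$k^{-1}AL_0F=\mathcal Dh+\big(1-\tfrac l2\big)h+l(\Phi-zh)-2l(l-1)k^{-1}A(k\Phi). \tag{4}$$

*Proof.* Direct differentiation gives
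$$\begin{aligned}
(D+n)\Delta_{n+2}M&=\Delta_nF,\\
(D+n)(QM)&=QF+rQ'M,\\
(D+n)(zF-lzM)&=z(D+l)F+QF+lr^2kM,\\
(D+n)(k\Phi)&=-r^2kM-\tfrac{Q'}r\Phi+2(l-1)k\Phi .
\end{aligned}$$
Hence
$$AL_0F=\Delta_{n+2}M-\tfrac12(D+l+2)M+z(D+n-l)M+QM+lk\Phi-2l(l-1)A(k\Phi).$$
By (3), $\Delta_{n+2}k+(z-\frac12)Dk+(nz+Q)k=2k$. Substitute $M=kh$ and use $2k'/k=-2zr$. ∎

### Degrees $l=0,1$

Here $f\in\mathcal Z$ exactly when $h$ is constant. Put $p=h'/r$ and $F_*=(D+n)k$. Then
$$r^2kp=F-F_*\frac{AF}{AF_*},$$
which for $N=3$, $l=1$ is the wave operator of [17].

By hypothesis, the right side of (4) equals $\lambda h$ plus a constant. Apply $r^{-1}\partial_r$. Since $(\Phi-zh)'=-zh'$, the nonlocal term disappears:
$$\big(\lambda+\tfrac l2\big)p=\mathcal Lp:=\Delta_{n+4}p-\big(\tfrac12+z\big)Dp-(8bx^{-2}+lz)p .$$

The function $p$ is smooth and radial on $\mathbb R^{n+4}$. It has polynomial growth, because $DM=F-nM$. Choose $j>0$ with $p=o(x^j)$. We have $\mathcal L1<0$ everywhere and $\mathcal Lx^j<0$ for large $r$. So $\psi=1+\epsilon x^j$ satisfies $\mathcal L\psi<0$ for small $\epsilon>0$.

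If $p\not\equiv0$, multiply it by a complex constant so that $|p|\le\psi$ everywhere and $p=\psi$ at some point. At that point,
$$0\le\operatorname{Re}(\lambda+\tfrac l2)\,\psi=\mathcal L\operatorname{Re}p\le\mathcal L\psi<0 .$$
Hence $p=0$ and $f\in\mathcal Z$.

### Degrees $l\ge2$

Now $L_0F=\lambda F$ and $h$ is bounded. Suppose $h\not\equiv0$. Let $\psi=x^a$, with $a\in(0,\frac12]$ to be chosen. Normalize $h$ so that $|h|\le\psi$ everywhere and $h=\psi$ at some radius $r$. At this radius put
$$\theta(t)=\frac{b+r^2}{b+r^2t^2}\ge1,\qquad A_j=\int_0^1t^{n-1}\theta^j\,dt,\qquad \rho=\frac{A_3}{A_2}\ge1 .$$
Applying $A$ to $(D+n)x^{-j}$ gives

$$(n-2j)A_j+2j\,\tfrac bx\,A_{j+1}=1. \tag{5}$$

In particular $\frac1n\le A_2\le\frac1{n-4}$. By Cauchy–Schwarz, $A_4\ge\rho A_3$. Comparing (5) for $j=2$ and $j=3$ therefore gives

$$(n-6)\rho+\tfrac{2b}x\,\rho(3\rho-2)\le n-4. \tag{6}$$

The terms of (4) containing $\Phi$ equal
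$$\mathcal N=[l-2l(l-1)A_2]\,\Phi(r)-2l(l-1)\int_0^1t^{n-1}\theta^2\,[\Phi(rt)-\Phi(r)]\,dt .$$
The first bracket is nonnegative, since $n-4\ge2(l-1)$. Let $\Psi(r)=\int_r^\infty k\psi s\,ds=z\psi/(1-a)$. Then $|\Phi|\le\Psi$ and
$$|\Phi(rt)-\Phi(r)|\le\Psi(rt)-\Psi(r)\le(\theta-1)\Psi(r).$$
Hence $|\mathcal N|\le[l-2l(l-1)A_2(2-\rho)]\Psi$. Also, by (3),
$$\mathcal D\psi=-a\psi\big[1-(2n+b-8+4a)x^{-1}-(12-4a)bx^{-2}\big].$$

Since $\operatorname{Re}\lambda+\frac l2-1\ge0$, the real part of (4) at the contact point gives $0\le\mathcal D\psi-lz\psi+|\mathcal N|$. Multiplying by $(1-a)x/\psi$, we obtain

$$8l(l-1)A_2(2-\rho)\le a\big[2n+b-8+4l+12b/x-(1-a)x\big]. \tag{7}$$

*Case $n\ge8$.* By (6), $\rho<2$ at every radius. So the left side of (7) is a positive continuous function of $r\in[0,\infty)$, independent of $a$. The bracket on the right is bounded above, and it is negative outside a bounded interval independent of $a$. For small $a$, (7) therefore fails at every radius.

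*Case $n=7$,* that is, $N=3$ and $l=b=2$. Take $a=1/16$. Then $\frac17\le A_2\le\frac13$ and $1\le\rho<3$. Inequalities (6) and (7) become

$$x\ge\frac{4\rho(3\rho-2)}{3-\rho},\qquad 256A_2(2-\rho)\le16+\frac{24}x-\frac{15}{16}x. \tag{8}$$

Suppose $\rho\le2$. The first inequality gives $24/x\le6(3-\rho)$. It also gives $x\ge32\rho-40$, because $44\rho^2-144\rho+120>0$. So the right side of the second inequality is at most $71.5-36\rho<36(2-\rho)$. Its left side is at least $36(2-\rho)$, a contradiction.

Suppose $\rho=2+d$ with $0<d<1$. Then $x\ge32+72d+84d^2$, so the right side is at most $-13-67d-78d^2$. The left side is at least $-86d$. This contradicts $78d^2-19d+13>0$.

Thus $h=0$, and Theorem C is proved. ∎

## 3. The linearized flow around a profile

Fix $\tau>0$ and a profile. The corresponding self-similar pair $(u,\nabla v)$ is bounded on $\{\frac12<|x|<2\}\times(-1,0)$. Interior parabolic estimates and scaling give

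$$|\nabla^jU|\lesssim\langle y\rangle^{-2-j},\qquad|\nabla^jB|\lesssim\langle y\rangle^{-1-j}. \tag{9}$$

On $X=C_0(\mathbb R^N)^{1+N}$, with the supremum norm, consider
$$L\binom fg=\binom{\Delta f-\frac12y\cdot\nabla f-f-\nabla\cdot(fB+Ug)}{\tau^{-1}(\Delta g+\nabla f)-\frac12y\cdot\nabla g-\frac12g}.$$
We do not require $g$ to be a gradient. Under the substitution

$$t=-e^{-s},\qquad x=\sqrt{-t}\,y,\qquad \tilde f=(-t)^{-1}f,\qquad \tilde g=(-t)^{-1/2}g, \tag{10}$$

the equation $\partial_s(f,g)=L(f,g)$ becomes

$$\tilde f_t=\Delta\tilde f-\nabla\cdot\big[(-t)^{-3/2}(fB+Ug)\big],\qquad\tau\tilde g_t=\Delta\tilde g+\nabla\tilde f. \tag{11}$$

Duhamel's formula and Gronwall's lemma give a strongly continuous semigroup $e^{sL}$ on $X$, with $\|e^{sL}\partial_j\|\lesssim s^{-1/2}$ for $0<s\le1$.

If the bracket in (11) is dropped, solutions stay bounded on $-1\le t<0$. By (10), the resulting free semigroup has norm $O(e^{-s/2})$. For fixed $s$, the difference of the two semigroups maps the unit ball to a set bounded in $C^{1/2}$ and pointwise by $C_s\langle y\rangle^{-1}$, because $|U|+|B|\lesssim\langle y\rangle^{-1}$. So the difference is compact, and the essential growth bound of $e^{sL}$ is at most $-\frac12$.

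By the theory of quasi-compact semigroups [6, §V.3], the spectrum of $L$ in $\operatorname{Re}\lambda\ge0$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the flow decays exponentially on the complementary spectral subspace. Let $\Pi$ be the spectral projection for these eigenvalues, and $E$ its real range. The operators $\Pi\partial_j=(e^L|_E)^{-1}\Pi e^L\partial_j$ are bounded. For some $\delta\in(0,\frac18]$,

$$\|e^{sL}(1-\Pi)\|\le Ce^{-2\delta s},\qquad\|e^{sL}(1-\Pi)\partial_j\|\le C(1+s^{-1/2})e^{-2\delta s}. \tag{12}$$

Fix a Euclidean norm on $E$ with $\langle L\xi,\xi\rangle\ge-\frac\delta2|\xi|^2$.

By (9), $E$ contains the independent symmetry modes
$$Z_0=\big(U+\tfrac12y\cdot\nabla U,\ \tfrac12B+\tfrac12y\cdot\nabla B\big),\qquad Z_j=\partial_j(U,B),\quad 1\le j\le N,$$
with eigenvalues $1$ and $\frac12$ respectively. We call the profile **stable** if they span $E$.

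Any $(f,g)\in E$ generates a solution of (11) for all $t<0$, which tends uniformly to zero as $t\to-\infty$. The curl of $\tilde g$ solves a heat equation, so $g$ is curl-free. A curl-free field in $C_0$ is a uniform limit of gradients of test functions: cut off and mollify its sublinear potential. Since $\dim E<\infty$, there is therefore a linear map

$$E\ni\xi\mapsto(\phi_\xi,\psi_\xi)\in C_c^\infty\times C_c^\infty\quad\text{with}\quad\Pi(\phi_\xi,\nabla\psi_\xi)=\xi. \tag{13}$$

## 4. A stable profile for small $\tau$

**Proposition 2.** For every $N\ge3$ and all small $\tau>0$ there is a stable profile.

*Proof.* Let $Y_\beta$ be the space of continuous functions or vector fields with finite norm $\sup\langle y\rangle^\beta|f|$. Put $Y=Y_{7/4}$.

**Step 1: integral operators.** For $\operatorname{Re}\lambda\ge0$ and $\tau\ge0$ define
$$R_{\tau,\lambda}f=\int_0^\infty(1+\tau\sigma)^{-1-\lambda}\,\nabla e^{\sigma\Delta}\big[f(\cdot/\sqrt{1+\tau\sigma})\big]\,d\sigma,$$
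$$J_\lambda F=\int_0^\infty(1+\sigma)^{-3/2-\lambda}\,\nabla\cdot e^{\sigma\Delta}\big[F(\cdot/\sqrt{1+\sigma})\big]\,d\sigma .$$
Note that $R_{0,\lambda}=R_0$. These are the Duhamel integrals for (11) from $t=-\infty$ to $t=-1$. Thus, for $\tau>0$, the equation $L(f,g)=\lambda(f,g)$ is equivalent to

$$f=-J_\lambda(fB+Ug),\qquad g=R_{\tau,\lambda}f. \tag{14}$$

Likewise, (2) is equivalent to $U=-J_0(UB)$ and $B=R_{\tau,0}U$.

Let $G_\sigma$ be the heat kernel. For $0\le\beta<N$,
$$|\nabla G_\sigma|*\langle\cdot\rangle^{-\beta}\lesssim\sigma^{-1/2}(\sigma+\langle y\rangle^2)^{-\beta/2}.$$
For $f$ in the unit ball of $Y_\beta$ with $\beta\le2$, the right side bounds the integrand of $R_{\tau,\lambda}f$. For $F$ in the unit ball of $Y_\beta$ with $\beta<3$, the integrand of $J_\lambda F$ obeys the same bound times $(1+\sigma)^{(\beta-3)/2}$. Integrating, we find that the following maps are bounded, uniformly in $\tau$ and $\lambda$:

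$$R_{\tau,\lambda}:Y\to Y_{3/4},\qquad J_\lambda:Y_\beta\to Y_\beta\ \ (0\le\beta<2),\qquad J_\lambda:Y_{9/4}\to Y_2\cap C^{1/2}. \tag{15}$$

The Hölder bound uses $[\nabla e^{\sigma\Delta}F]_{1/2}\lesssim\sigma^{-3/4}\|F\|_\infty$. The embedding $Y_2\cap C^{1/2}\subset Y$ is compact. All these operators are holomorphic in $\operatorname{Re}\lambda>0$.

Moreover, uniformly for bounded $\lambda$,

$$\|R_{\tau,\lambda}-R_0\|_{Y\to Y_{1/2}}\to0\quad\text{as }\tau\to0. \tag{16}$$

Indeed, the bounds above make the contributions of $|y|>m$ and of $\sigma\notin[1/m,m]$ uniformly small for large $m$. On the remaining compact set of $(y,\sigma)$, the kernel
$$(1+\tau\sigma)^{N/2-1-\lambda}\nabla G_\sigma(y-\sqrt{1+\tau\sigma}\,y')$$
converges uniformly in $L^1(dy')$.

**Step 2: the profile.** Put $K_0(\lambda)f=-J_\lambda(fR_0Q+QR_0f)$. By (15), this operator is compact on $Y$, with range in $Y_2$. We have

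$$\big(\lambda+1+\tfrac12y\cdot\nabla-\Delta\big)J_\lambda F=\nabla\cdot F. \tag{17}$$

So $f=K_0(\lambda)f$ implies $L_0f=\lambda f$, and $f$ is smooth by elliptic regularity. By Theorem C, $I-K_0(\lambda)$ is invertible unless $\lambda=1$ or $\lambda=\frac12$. At these points its kernel has dimension $1$ and $N$ respectively.

Consider $U\mapsto U+J_0(UR_{\tau,0}U)$ on real radial functions in $Y$. By (15) and (16), its quadratic part is norm-continuous in $\tau$ at $\tau=0$. At $\tau=0$ the map vanishes at $Q$, with invertible derivative $I-K_0(0)$. The contraction principle gives zeros $U_\tau\to Q$ in $Y$.

Put $B_\tau=R_{\tau,0}U_\tau$. By (15) and (16), $U_\tau\to Q$ in $Y_2$. Hence $U_\tau\simeq\langle y\rangle^{-2}$. The kernel bound with $\beta=2$ gives $B_\tau\in Y_1$. By elliptic regularity, $(U_\tau,B_\tau)$ is a profile.

**Step 3: location of the eigenvalues.** Put
$$K_\tau(\lambda)f=-J_\lambda(fB_\tau+U_\tau R_{\tau,\lambda}f).$$
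Then $K_\tau(\lambda)\to K_0(\lambda)$ in operator norm on $Y$, uniformly for bounded $\lambda$.

If $0\ne(f,g)\in X$ solves (14), then (15) gives first $f\in Y_1$ and then $f\in Y$. So $0\ne f=K_\tau(\lambda)f$.

Suppose $\tau_j\to0$, $\operatorname{Re}\lambda_j\ge0$, $f_j=K_{\tau_j}(\lambda_j)f_j$ and $\|f_j\|_Y=1$. By (15), a subsequence converges in $Y$ to some nonzero $f\in Y_2$. By (17), $\lambda_jf_j$ is bounded in distributions, so $\lambda_j$ is bounded. Any limit point $\lambda$ satisfies $L_0f=\lambda f$, and so equals $1$ or $\frac12$.

Thus, for small $\tau$, $I-K_\tau(\lambda)$ is invertible in $\operatorname{Re}\lambda\ge0$ outside the discs of radius $\frac18$ about $1$ and $\frac12$.

**Step 4: counting.** We use the Gohberg–Sigal theorem [9]. For a holomorphic family $I-K(\lambda)$, with $K$ compact and $I-K$ invertible on a circle, the total multiplicity inside the circle is stable under small uniform perturbations. The multiplicity at a point is at least the dimension of the kernel. Equality holds exactly when there is no chain

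$$f_0=Kf_0\ne0,\qquad f_1=Kf_1+(\partial_\lambda K)f_0. \tag{18}$$

For $\tau=0$, equation (17) and its $\lambda$-derivative turn (18) into $(L_0-\lambda)f_1=f_0$, with $f_1\in Y_2$. Theorem C gives $f_1\in\mathcal Z$. This is impossible, since $L_0$ is diagonalizable on $\mathcal Z$.

The total multiplicities in the two discs are therefore $1$ and $N$, for $\tau=0$ and for small $\tau$. The first components of $Z_0,\dots,Z_N$ exhaust them. So $L$ has no other eigenvectors with $\operatorname{Re}\lambda\ge0$, and $K_\tau$ has no chain (18).

Finally, suppose $(L-\lambda)(f_1,g_1)=(f_0,g_0)$, where $(f_0,g_0)$ is an eigenvector for $\lambda$. Apply Duhamel's formula to the solution $e^{\lambda s}[(f_1,g_1)+s(f_0,g_0)]$. It gives
$$g_1=Rf_1+(\partial_\lambda R)f_0,\qquad f_1=-J(f_1B_\tau+U_\tau g_1)-(\partial_\lambda J)(f_0B_\tau+U_\tau g_0).$$
As in Step 3, $f_1\in Y$, and we obtain a chain (18). This contradiction shows that the profile is stable. ∎

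## 5. Blow-up in a bounded domain

We use standard facts about the Neumann heat semigroup on bounded time intervals. Its kernel satisfies
$$G+\sqrt t\,(|\nabla_xG|+|\nabla_{x'}G|)\le Ct^{-N/2}e^{-c|x-x'|^2/t}.$$
It is strongly continuous on $\{\varphi\in C^1(\bar\Omega):\partial_n\varphi=0\}$, where $\|\nabla e^{t\Delta}\varphi\|_\infty\le C\|\nabla\varphi\|_\infty$ (see [19, Ch. 3]). Consequently (1) is locally well posed in $\mathcal X$, with continuous dependence. The mass $\int u$ is conserved, and solutions continue as long as $u$ and $\nabla v$ are bounded.

Fix a profile, $\varrho>0$, and a cutoff $0\le\chi_0\le1$ equal to $1$ on $\{|x|\le1\}$ and supported in $\{|x|<2\}$. Given a solution, a time $T$ and a point $a$ with $\operatorname{dist}(a,\partial\Omega)\ge3\varrho$, put
$$\ell=\sqrt{T-t},\qquad s=\log\frac T{T-t},\qquad y=\frac{x-a}\ell,\qquad \chi=\chi_0\Big(\frac{x-a}\varrho\Big),$$
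$$H(s,y)=(\ell^2u-U,\ \ell\nabla v-B),\qquad h=\chi H\in X .$$
We write $\|H(s)\|$ for the supremum over $x\in\Omega$.

**Proposition 3.** Given $m,C_1>0$, the following holds for all small $\epsilon>0$. Let $\xi\mapsto(u_0,v_0,T,a)$ be continuous on $\{\xi\in E:|\xi|\le2\epsilon\}$, with $(u_0,v_0)\in\mathcal X$, $\operatorname{dist}(a,\partial\Omega)\ge3\varrho$, and
$$\int u_0\le m,\qquad 0<T\le\epsilon^4,\qquad\|H(0)\|\le C_1\epsilon,\qquad|\Pi h(0)-\xi|<\epsilon .$$
Then for some $\xi$ the solution blows up at $(a,T)$ with profile $(U,B)$.

*Proof.* Let $\theta(s)=\epsilon e^{-\delta s}$, so that $\ell\le\theta^2$. Suppose that on an interval $[0,s_1]$
$$|\Pi h|\le\theta,\qquad\|H\|\le\Lambda\theta,$$
where $\Lambda>\max(1,C_1)$ and $\Lambda^2\epsilon\le1$. We first show that $\|H\|\le C\theta$ on this interval, with $C$ independent of $\Lambda$ and $\epsilon$.

**Interior estimate.** The cutoff $\chi$ commutes with $\partial_s+\frac12y\cdot\nabla$, and its $y$-derivatives are $O(\ell)$. Write the commutators in divergence form, for example
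$$\chi\Delta f=\Delta(\chi f)-2\nabla\cdot(f\nabla\chi)+f\Delta\chi .$$
The term $-v$ in (1) contributes $O(\ell^2)$. We obtain

$$\partial_sh=Lh+F_0+\sum_{j=1}^N\partial_jF_j,\qquad\sum_{j=0}^N\|F_j\|\le C(\ell+\|H\|^2)\le C\Lambda^2\theta^2\le C\theta. \tag{19}$$

Duhamel's formula and (12) give $\|(1-\Pi)h\|\le C\theta$. Hence $|H|\le C\theta$ where $|x-a|\le\varrho$.

**Exterior estimate.** For $0<\sigma\le\varrho$, let $|\cdot|_\sigma$ denote the supremum over $\Omega\cap\{|x-a|\ge\sigma\}$. We claim that

$$|u(t)|_{2\sigma}\le C_\sigma+C\epsilon T^{-1}+C\int_0^t(t-t')^{-1/2}\,|u\nabla v(t')|_\sigma\,dt', \tag{20}$$

$$|\nabla v(t)|_{2\sigma}\le C_\sigma+C\epsilon T^{-1/2}+C\int_0^t(t-t')^{-1/2}\,|u(t')|_\sigma\,dt'. \tag{21}$$

To see this, use Duhamel's formula in $\Omega$ and split the spatial integrals at $|x'-a|=\sigma$. On the inner part the kernels are bounded by $C_\sigma$. Since $\int u\le m$ and $\|\nabla v\|_\infty\le C/\ell$, this part contributes at most $C_\sigma$. The outer part gives the integrals in (20) and (21), together with $|u_0|_\sigma\le C_\sigma+C_1\epsilon/T$.

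It remains to treat $v_0$. Let
$$\varphi=\chi_0\Big(\frac{2(x-a)}\sigma\Big)\Big[V\Big(\frac{|x-a|}{\sqrt T}\Big)-V\Big(\frac\sigma{\sqrt T}\Big)\Big].$$
This function is supported in $\{|x-a|<\sigma\}$ and bounded there by $C\log(\sigma/|x-a|)$. So it is bounded in $L^1$ and contributes at most $C_\sigma$. The remainder satisfies $\|\nabla(v_0-\varphi)\|_\infty\le C_\sigma+C_1\epsilon T^{-1/2}$. This proves the claim.

For $\kappa>\frac12$,
$$\int_0^t(t-t')^{-1/2}(T-t')^{-\kappa}\,dt'\le C_\kappa(T-t)^{1/2-\kappa}.$$
Note that $\theta=\epsilon T^{-\delta}(T-t)^\delta$ and $|u\nabla v|_{\varrho/4}\le C\Lambda^2\theta^2\ell^{-3}$. So (20) gives
$$\ell^2|u|_{\varrho/2}\le C(\ell^2+\epsilon e^{-s}+\Lambda^2\theta^2)\le C\theta .$$
Then (21) gives $\ell|\nabla v|_\varrho\le C\theta$. Also $|U|+|B|\le C\ell$ where $|x-a|\ge\varrho$. Altogether, $\|H\|\le C\theta$.

Now fix $\Lambda>2C$. By continuity, the solution exists and satisfies $\|H\|\le\Lambda\theta$ as long as $|\Pi h|\le\theta$.

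**Choice of $\xi$.** Suppose that $s^*(\xi)=\inf\{s\ge0:|\Pi h(s)|\ge\theta(s)\}$ is finite for every $\xi$. If $|\Pi h|=\theta$ at $s^*$, then (19) gives, at $s^*$ and for small $\epsilon$,
$$\tfrac12\tfrac d{ds}\big(|\Pi h|^2-\theta^2\big)\ge\tfrac\delta2\theta^2-C\Lambda^2\theta^3>0 .$$
Hence $s^*$ is continuous, and $\xi\mapsto\Pi h(s^*(\xi))$ is a continuous map without zeros.

On $|\xi|=2\epsilon$ we have $s^*=0$, so this map is within $\epsilon$ of the identity there. Its Brouwer degree is then $1$, a contradiction. Thus, for some $\xi$, $\|H(s)\|\le\Lambda\epsilon e^{-\delta s}$ for all $s\ge0$.

**Boundedness away from $a$.** For this solution, $|\nabla v|_\sigma\lesssim(T-t)^{\delta-1/2}$ for every $\sigma$. By (20), a bound $|u|_\sigma\lesssim(T-t)^{-\kappa}$ implies the same bound for $|u|_{2\sigma}$ with $\kappa$ replaced by $\max(\kappa-\delta/2,0)$. Start from $\kappa=1$ and iterate finitely often. Since $\sigma$ is arbitrary, $u$ is bounded away from $a$. By (21), so is $\nabla v$. ∎

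### Construction of the data

Let $(\bar u,\bar v)\in\mathcal X$, $a_0\in\Omega$, and $4\varrho<\operatorname{dist}(a_0,\partial\Omega)$. With $\chi$ centred at $a_0$ and $y_0=(x-a_0)/\sqrt{T_0}$, put
$$u^\circ=\bar u+\chi\,T_0^{-1}U(y_0),\qquad v^\circ=\bar v+\chi\,\big[V(y_0)-V(2\varrho/\sqrt{T_0})\big].$$
The added terms are supported in $\{|x-a_0|\le2\varrho\}$. Uniformly in $\varrho$ and $T_0$,
$$|u^\circ-\bar u|\le C|x-a_0|^{-2},\qquad|\nabla(v^\circ-\bar v)|\le C|x-a_0|^{-1}.$$
So the mass is uniformly bounded, and for small $\varrho$ the pair $(u^\circ,v^\circ)$ is as close as we like to $(\bar u,\bar v)$ in $L^p\times W^{1,q}$. Relative to $(T_0,a_0)$ we have $\|H(0)\|=O(\sqrt{T_0})$. In what follows we choose first $\varrho$, then $\epsilon$, then $T_0$, each sufficiently small.

**Proof of Theorem A.** Use the stable profile of Proposition 2. Let $(u_0,v_0)$ be any datum in a small $\mathcal X$-neighbourhood of $(u^\circ,v^\circ)$, so that $\|H(0)\|<\epsilon^2$ relative to $(T_0,a_0)$. For $\xi=\sum_{j=0}^N\xi_jZ_j$, keep this datum fixed and put
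$$T=T_0(1+\xi_0),\qquad a=a_0+\sqrt{T_0}\,(\xi_1,\dots,\xi_N).$$
Then $y_0=\sqrt{1+\xi_0}\,y+(\xi_1,\dots,\xi_N)$. Taylor's formula and (9) give $H(0)=\xi+O(\epsilon^2)$ relative to $(T,a)$. Hence also $\Pi h(0)=\xi+O(\epsilon^2)$.

Proposition 3 shows that the solution blows up with the given profile. The union of all these neighbourhoods is the required set. ∎

**Proof of the density statement in Theorem B.** Use any profile, and keep $(T,a)=(T_0,a_0)$. With the map (13), put
$$u_0=u^\circ+T_0^{-1}\phi_\xi(y_0),\qquad v_0=v^\circ+\psi_\xi(y_0).$$
Since $U>0$ and the $\phi_\xi$ have a common compact support, $u_0\ge0$ for small $\epsilon$ and $T_0$. The corrections tend to zero in $L^p\times W^{1,q}$ as $T_0\to0$. Finally, $\|H(0)\|\le C_1\epsilon$ and $\Pi h(0)=\xi+O(\sqrt{T_0})$. So Proposition 3 applies. ∎

## 6. Profiles for every $\tau$

The following proposition completes the proof of Theorem B.

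**Proposition 4.** If $3\le N\le9$ and $\tau>0$, there are profiles with $U(0)$ arbitrarily large.

Let $\nu=N-2$. We look for $U=(D+N)W$ and $B=-Zy$, with $W$ and $Z$ radial. Then (2) follows from

$$\Delta_{N+2}W+Z(D+N)W=\big(1+\tfrac D2\big)W,\qquad\Delta_{N+2}(Z-W)=\tau\big(1+\tfrac D2\big)Z. \tag{22}$$

In terms of $P=r^2W$ and $S=r^2Z$, this reads

$$(D-2+S)(D+\nu)P=\tfrac{r^2}2DP,\qquad(D-2)(D+\nu)(S-P)=\tfrac{\tau r^2}2DS. \tag{23}$$

Here $r^2U=(D+\nu)P$. The constant pair $P=S=2$ is a solution. The linearization at this solution, for $\pi=(p,q)$, is

$$\mathcal E\pi:=\binom{D(D+\nu)p+2\nu q-\frac{r^2}2Dp}{(D-2)(D+\nu)(q-p)-\frac{\tau r^2}2Dq}=0. \tag{24}$$

The indicial roots at $r=0$ are $2$, $-\nu$, $\gamma$ and $\bar\gamma$, where
$$\gamma=-\tfrac\nu2+i\omega,\qquad\omega=\tfrac12\sqrt{\nu(8-\nu)}>0 .$$
Frobenius' method gives solutions
$$\pi_\gamma=r^\gamma\big[(1,1)+O(r^2)\big],\qquad\pi_{\rm reg}=r^2\big[(-\nu,N)+O(r^2)\big],$$
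where the brackets are entire functions of $\eta=r^2$. Let $\mathcal I$ be the span of $\operatorname{Re}\pi_\gamma$, $\operatorname{Im}\pi_\gamma$ and $\pi_{\rm reg}$. It is a hyperplane in the four-dimensional space of real solutions of (24).

### 6.1 Outer solutions

Let primes denote $d/d\eta$. For $\pi=(P-2,S-2)$, system (23) has the form
$$\pi''-\mathsf M\pi'=\eta^{-1}E_1(\pi)\pi'+\eta^{-2}E_2(\pi)\pi=:\mathcal G,\qquad\mathsf M=\frac14\begin{pmatrix}1&0\\1&\tau\end{pmatrix},$$
where $E_1,E_2$ are affine matrix functions. For $d\in\mathbb R^2$ with $|d|\le1$, consider
$$\pi'(\eta)=-\int_\eta^\infty e^{(\eta-\sigma)\mathsf M}\mathcal G(\sigma)\,d\sigma,\qquad\pi(\eta)=d-\int_\eta^\infty\pi' .$$
The eigenvalues of $\mathsf M$ are positive. So for large $\eta_1$ this is a contraction for $\pi'$ on the unit ball of the norm $\sup_{\eta\ge\eta_1}\eta^{3/2}|\pi'|$.

The solution $\pi^{\rm out}_d$ is smooth in $d$, and $\pi_0^{\rm out}=0$. Given $r_0>0$, it extends to $r\ge r_0$ for small $d$, with $|\pi_d^{\rm out}|+|D\pi_d^{\rm out}|\le C|d|$.

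Its derivative at $d=0$ is a linear isomorphism $\mathcal O$ from $\mathbb R^2$ onto a plane $\mathcal T$ of solutions of (24). The solution $\pi=\mathcal Od$ satisfies $\pi\to d$ and $\pi'=O(\eta^{-3/2})$ as $\eta\to\infty$.

**Lemma 5.** For every $\tau>0$: (a) $\pi_{\rm reg}\notin\mathcal T$, and (b) $\mathcal T\not\subset\mathcal I$.

*Proof.* In the variable $\eta$, (24) reads
$$p''=\tfrac14p'-\tfrac N{2\eta}p'-\tfrac\nu{2\eta^2}q,\qquad(q-p)''=\tfrac\tau4q'-\tfrac\nu{2\eta}(q-p)'+\tfrac\nu{2\eta^2}(q-p).$$
So $\mathbf x=(p,\ q-4q'/\tau,\ \eta p',\ q')$ satisfies, for complex $|\eta|\ge1$,

$$\mathbf x'=\big[\operatorname{diag}(0,0,\tfrac14,\tfrac\tau4)+O(1/|\eta|)\big]\mathbf x. \tag{25}$$

Apply Gronwall's lemma along rays. Solutions of (25) grow at most exponentially, and at most polynomially in $\operatorname{Re}\eta\le0$. Solutions of the adjoint system grow at most exponentially, and at most polynomially on the imaginary axis.

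(a) If $\pi_{\rm reg}\in\mathcal T$, it is bounded for $\eta>0$. By the Phragmén–Lindelöf principle in the two right quadrants, it has polynomial growth in the whole plane. It is therefore a polynomial in $\eta$, of some degree $j\ge1$. The coefficient of $\eta^{j+1}$ in (24) forces its leading coefficient to vanish, a contradiction.

(b) Let $\mathcal E^*$ be the formal adjoint of $\mathcal E$ in $L^2(dr/r)$. Its indicial roots are $-2,\nu,-\gamma,-\bar\gamma$. So $\mathcal E^*\zeta=0$ has a solution $\zeta=(\zeta_1,\zeta_2)=r^\nu\mathbf a(\eta)$, with $\mathbf a$ entire and nonzero.

For each solution $\pi$ of (24), the Lagrange boundary form $[\zeta,\pi]$ is independent of $r$. It is bilinear in $(\zeta,D\zeta)$ and $(\pi,D\pi)$, with coefficients polynomial in $\eta$. Its terms containing $D\pi$ are $(\zeta_1-\zeta_2)Dp+\zeta_2Dq$.

As a linear form in $\mathbf x$, it solves the adjoint of (25). Hence $\mathbf a$ has exponential type and polynomial growth on the imaginary axis. Letting $r\to0$ shows that $[\zeta,\pi]=0$ for $\pi\in\mathcal I$.

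Suppose $\mathcal T\subset\mathcal I$. For large $\eta$, the plane $\mathcal T$ is a graph $\pi'=\mathsf R(\eta)\pi$ with $\mathsf R=O(\eta^{-3/2})$. For an arbitrary solution of (24), the quantity $\Theta=\pi'-\mathsf R\pi$ satisfies a closed equation
$$\Theta'=(\mathsf M+O(1/\eta))\Theta .$$
Since $[\zeta,\cdot]$ vanishes on $\mathcal T$, we have $[\zeta,\pi]=2\eta(\zeta_1-\zeta_2,\zeta_2)\cdot\Theta$. The vector multiplying $\Theta$ therefore solves the adjoint of this closed equation. So $\mathbf a$ decays exponentially as $\eta\to+\infty$.

By Phragmén–Lindelöf, $e^{c\eta}\mathbf a$ has polynomial growth in $\operatorname{Re}\eta\ge0$ for some $c>0$. The Paley–Wiener–Schwartz theorem then gives distributions $\mathsf m_1,\mathsf m_2$ in a variable $\sigma$, compactly supported in $(0,\infty)$, with $\mathbf a_i(\eta)=\langle\mathsf m_i,e^{-\sigma\eta}\rangle$. For large $s$,
$$\int_0^\infty\zeta_i\,r^s\,\frac{dr}r=\tfrac12\Gamma\Big(\frac{s+\nu}2\Big)m_i(s),\qquad m_i(s):=\langle\mathsf m_i,\sigma^{-(s+\nu)/2}\rangle .$$

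Test $\mathcal E^*\zeta=0$ against $(r^s,0)$ and $(0,r^s)$, and cancel common factors:
$$\begin{aligned}
s\,m_1(s)-(s-2)\,m_2(s)&=\tfrac s4\,m_1(s+2),\\
2\nu\,m_1(s)+(s-2)(s+\nu)\,m_2(s)&=\tfrac{\tau s(s+\nu)}4\,m_2(s+2).
\end{aligned}$$
The $m_i$ are entire, so these identities hold for all $s$. The determinant on the left is $(s-2)(s^2+\nu s+2\nu)$, which is nonzero for real $s\le0$.

At $s=0$ the right sides vanish. By induction, $m_i(-2j)=0$ for all integers $j\ge0$. Thus the compactly supported distributions $\sigma^{-\nu/2}\mathsf m_i$ annihilate all polynomials, and so they vanish. This contradicts $\mathbf a\ne0$. ∎

### 6.2 Inner solutions

Let $\bar V$ be the radial solution of $\Delta\bar V+e^{\bar V}=0$ with $\bar V(0)=0$, and put $\bar P=-D\bar V$. Then
$$(D+\nu)\bar P=r^2e^{\bar V}>0,\qquad(D-2+\bar P)(D+\nu)\bar P=0,$$
and $\bar P\sim r^2/N$ at $0$. For $3\le N\le9$, the orbit $(\bar P,D\bar P)$ converges to the stable focus $(2,0)$ [14]. Hence, for some $c_0\in\mathbb C\setminus\{0\}$,

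$$\bar P=2+\operatorname{Re}(c_0r^\gamma)+O(r^{-\nu})\quad\text{as }r\to\infty, \tag{26}$$

and this expansion can be differentiated.

For $0<\mu<r_0\le1$, put $\bar P_\mu(r)=\bar P(r/\mu)$ and
$$w_0=\min\{1,(r/\mu)^{-\nu/2}\},\qquad w_1=\min\{(r/\mu)^2,(r/\mu)^{-\nu/2}\}.$$
Then $|D\bar P_\mu|\lesssim w_1$ and $(D+\nu)\bar P_\mu\simeq w_1/w_0$.

On $(0,r_0]$, write $P=\bar P_\mu+\phi$ and $S=P+\psi$. For any $\kappa\in\mathbb R$, system (23) follows from

$$(D-2+\bar P_\mu)(D+\nu)\phi+\phi\,(D+\nu)\bar P_\mu=\tfrac{r^2}2DP-\psi\,(D+\nu)\bar P_\mu-(\phi+\psi)(D+\nu)\phi, \tag{27}$$

$$\psi=\kappa\Big(\frac\mu{r_0}\Big)^{\nu/2}r^2-\frac\tau{2N}\int_0^{r_0}\min\Big\{\Big(\frac\sigma r\Big)^\nu,\Big(\frac r\sigma\Big)^2\Big\}\,DS(\sigma)\,\sigma\,d\sigma. \tag{28}$$

In the variable $\log(r/\mu)$, the coefficients on the left of (27) converge exponentially at both ends. The limiting exponents are $2,-\nu$ at $-\infty$ and $\gamma,\bar\gamma$ at $+\infty$. So the propagator for $(\phi,D\phi)$ from $\sigma$ to $r\ge\sigma$ has norm at most $Cw_1(r)/w_1(\sigma)$. We invert the left side of (27) by variation of constants from $r=0$.

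Use the norms
$$\|\phi\|=\sup\frac{|\phi|+|D\phi|}{r^2w_1},\qquad\|\psi\|=\sup\frac{|\psi|+|D\psi|}{r^2w_0}.$$
Note that $w_0$ is nonincreasing, $r^{\nu/2}w_0$ is nondecreasing, and $\int_r^\infty w_1\,d\sigma/\sigma\lesssim w_0(r)$. It follows that the map $(\phi,\psi)\mapsto(\hat\phi,\hat\psi)$ defined by (27) and (28) satisfies
$$\begin{aligned}
\|\hat\psi\|&\le C(1+|\kappa|)+Cr_0^2(\|\phi\|+\|\psi\|),\\
\|\hat\phi\|&\le C(1+\|\psi\|)+Cr_0^2\|\phi\|(1+\|\phi\|+\|\psi\|),
\end{aligned}$$
with $C$ independent of $\mu$ and $r_0$. The corresponding estimates hold for differences.

Given $\kappa_0$, choose $r_0$ small. For all $\mu<r_0$ and $|\kappa|\le\kappa_0$, the map preserves a product of balls whose radii depend only on $\kappa_0$. It is a contraction there for the norm $\|\psi\|+c\|\phi\|$, with $c$ small. We obtain solutions $(P,S)$ that depend continuously on $(\mu,\kappa)$.

For these solutions, $r^2U=(D+\nu)\bar P_\mu+O(r_0^2w_1)>0$. The functions $W,Z,DW,DZ$ are bounded near $0$. So the singularity in (22), viewed in $\mathbb R^{N+2}$, is removable. Thus $U$ and $B$ are smooth at the origin, and $U(0)=\mu^{-2}$.

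Now take $\mu=e^{-(\vartheta+2\pi j)/\omega}$, with $\vartheta$ in a compact interval and $j\to\infty$. Put $\epsilon=\mu^{\nu/2}$. By the bounds above and (23), the functions $\epsilon^{-1}(P-2,S-2)$ are precompact in $C^1_{\rm loc}((0,r_0])$. By (26) and (28), every limit solves (24) and satisfies

$$(p,q)=\operatorname{Re}(c_0e^{i\vartheta}r^\gamma)(1,1)+O(r^{2-\nu/2}),\qquad(D+\nu)(q-p)(r_0)=N\kappa\,r_0^{2-\nu/2}. \tag{29}$$

The first condition determines the solution up to a multiple of $\pi_{\rm reg}$. For small $r_0$, the second condition fixes this multiple. The limit is therefore unique and has the form
$$I(\vartheta,\kappa)=e_1\cos\vartheta+e_2\sin\vartheta+\kappa e_3,$$
where $e_1,e_2,e_3$ is a basis of $\mathcal I$ and $e_3$ is a multiple of $\pi_{\rm reg}$. The same argument along convergent sequences of parameters shows that the convergence is uniform in $(\vartheta,\kappa)$.

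### 6.3 Matching

By Lemma 5, $\mathcal I\cap\mathcal T$ is a line different from $\mathbb R\pi_{\rm reg}$. So it contains a solution
$$\pi_*=\operatorname{Re}(c_0e^{i\vartheta_*}\pi_\gamma)+c_*\pi_{\rm reg}=\mathcal Od_* .$$
This solution does not depend on $r_0$, and $(D+\nu)(q_*-p_*)=O(r^{2-\nu/2})$ on $(0,1]$. By (29), we may therefore choose first $\kappa_0$ and then $r_0$ so that $\pi_*=I(\vartheta_*,\kappa_*)$ with $|\kappa_*|<\kappa_0$.

Let $\mathcal F_j(\vartheta,\kappa,d)\in\mathbb R^4$ be the Cauchy data at $r_0$ of
$$\epsilon^{-1}\big[(P-2,S-2)-\pi^{\rm out}_{\epsilon d}\big].$$
The maps $\mathcal F_j$ are continuous. Near $(\vartheta_*,\kappa_*,d_*)$ they converge uniformly to the Cauchy data of $I(\vartheta,\kappa)-\mathcal Od$.

The limit map vanishes at $(\vartheta_*,\kappa_*,d_*)$. The range of its derivative there contains $\partial_\vartheta I$, $e_3$ and $\mathcal T$. Since $\pi_*\in\mathcal T$, and since $\pi_*,\partial_\vartheta I,e_3$ span $\mathcal I$, this range is $\mathcal I+\mathcal T$. By Lemma 5(b), it is the whole solution space.

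The zero is therefore nondegenerate. By Brouwer degree, $\mathcal F_j$ has a nearby zero for every large $j$.

Each such zero gives a smooth solution of (2) on $\mathbb R^N$. We have $U>0$ for $r\le r_0$. For $r\ge r_0$, we have $r^2U=2\nu+O(\epsilon)$ and $r|B|=2+O(\epsilon)$. So $(U,B)$ is a profile, and $U(0)=\mu^{-2}\to\infty$ as $j\to\infty$. This proves Proposition 4 and Theorem B. ∎
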